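\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title[Wall-crossing in all genera]{Wall-crossing for Gromov-Witten classes of all genera under variation of git quotient}
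\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gonz\'alez and Woodward compared the genus zero graph potentials of two geometric invariant theory (git) quotients separated by a wall whose stabilizers have dimension at most one. We compare the Gromov-Witten classes of orbifold quotients in every genus. Across a discrepant wall of that kind, the theory of one quotient is a Givental transform of the direct sum of the theories of the other quotient and of an orbifold attached to the wall. For birational wall-crossings with arbitrary reductive stabilizers, we show that the theory of a relatively minimal quotient continues analytically to a direct summand of the theory of any other. In the crepant case the two theories are expansions of a single theory with rational coefficients. This is a form of the crepant transformation conjecture in all genera.
\end{abstract}

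\maketitle
\tableofcontents

\section{Introduction}

\subsection{The quantum Kalkman formula}

Let a complex reductive group $G$ act on a smooth projective variety $X$. The git quotient $X\qu G$ changes when the polarization crosses a wall \cite{DH}, \cite{Th}, and Kalkman \cite{Ka} computed the effect on intersection pairings. Gonz\'alez and Woodward \cite{GW} proved a quantum version,
\begin{equation}\label{gw}
\tau_{X\qu_+G}\,\kappa^G_{X,+}-\tau_{X\qu_-G}\,\kappa^G_{X,-}=\sum_{t,[\zeta]}\Res_\xi\tau_{X,\zeta,t}.
\end{equation}
On the left are the graph potentials, which count maps from a parametrized projective line, composed with the quantum Kirwan maps. On the right are twisted gauged invariants of the walls. The formula assumes stable=semistable on the master space $\P(\mathcal L_-\oplus\mathcal L_+)$, so that stabilizers on the walls have dimension at most one. For crepant walls it is shown in \cite{GW} that the right side, viewed as a distribution in a Novikov variable, vanishes almost everywhere.

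In this paper the domain curve has any genus and varies in moduli. The wall term becomes an ordinary Gromov-Witten theory (Theorem \ref{main}). Equality almost everywhere becomes equality of rational functions, and the restriction on the dimension of the stabilizers is removed (Theorem \ref{general}).

We work in the following setting. Let $\XX=U/G$ be a connected quotient stack, where $U$ is smooth and quasi-projective and has a projective good quotient $X_0$. The main example is the semistable locus $U\subset X$ of a polarization lying on a wall. Fix an integral ample class $\omega$ on $X_0$. For a line bundle $L$ on $\XX$, let $\XX(L)\subset\XX$ be the $L$-semistable locus relative to $X_0$. If its stabilizers are finite then it is an {\em orbifold}, by which we mean a smooth Deligne-Mumford stack with projective coarse space. The letter $N$ denotes a sufficiently large and divisible integer.

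\subsection{Gromov-Witten classes and the Givental action}

For an orbifold $Y$ let $H(Y)=H^*(IY,\C)$ be the Chen-Ruan cohomology with its Poincar\'e pairing. Odd classes are included, and degrees are halved so that divisors have degree one. The Gromov-Witten classes \cite{AGV} are maps $\Omega^Y_{g,n,d}:H(Y)^{\otimes n}\to H^*(\Mbar_{g,n})$. We take $n\ge1$ and $2g-2+n>0$. For an even class $\sigma$ and Novikov variables $\mathsf q^d$ put
\[
\Omega^Y_\sigma(\alpha_1,\dots,\alpha_n)=\sum_{d,k}\frac{\mathsf q^d}{k!}\,\pi_*\Omega^Y_{g,n+k,d}(\alpha_1,\dots,\alpha_n,\sigma,\dots,\sigma),
\]
where $\pi$ forgets the last $k$ points. This is a cohomological field theory (CohFT) with unit. If $Y$ maps to $X_0$, then $\mathsf q^d$ will contain a factor $Q^{\bar d}$ recording the numerical class of the image curve. Series in $Q$ are completed by $\omega$-degree.

We recall two operations on CohFTs \cite{Gi}, \cite[Section 2]{PPZ}. For $R(z):H\to H'[[z]]$ let $R^\dagger(z)$ be the adjoint of $R(-z)$, and call $R$ an {\em isometry} if $R^\dagger=R^{-1}$. If $\Omega'$ is a CohFT on $H'$, then $R^*\Omega'$ is the CohFT on $H$ given by the sum over stable graphs with $\Omega'$ at the vertices, $R(-\psi)$ on the legs, and
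\[
\frac{\eta'^{-1}-(R(-\psi)\otimes R(-\psi'))\,\eta^{-1}}{\psi+\psi'}
\]
on the edges. Here $\eta,\eta'$ are the pairings. The sum is finite, and $(R_2R_1)^*=R_1^*R_2^*$. The {\em translation} of $\Omega$ by $T\in zH[[z]]$ is
\[
T\Omega=\sum_k\frac1{k!}\,\pi_*\Omega(\dots,T(\psi_{n+1}),\dots,T(\psi_{n+k})).
\]
Translations compose additively, and $T(R^*\Omega')=R^*((R(-z)T)\Omega')$. If $\Omega$ has a unit, $e\in H[[z]]$, and $e(0)$ is close to $c\cdot1$ for an invertible scalar $c$, we set
\[
\Omega^e=c^{2-2g-n}\,T\Omega,\qquad T=z\,(1-e(-z)/c).
\]
By the dilaton equation this does not depend on $c$. On a direct sum we allow one scalar for each summand. The theory $R^*(\Omega')^{R1}$ has unit $1$, by \cite[Proposition 2.12]{PPZ}, whose proof uses only that $T(0)=0$ and that the translation converges.

\begin{remark}\label{finite}
Scalars in $\sigma$ have no effect, and a divisor class $D$ in $\sigma$ multiplies $\mathsf q^d$ by $e^{D\cdot d}$. We always interpret such terms in this way. Inserting a term of $\sigma$ of degree greater than one, or a term $\alpha z^k$ of $T$ with $\deg\alpha+k>1$, raises the degree on $\Mbar_{g,n}$ by an amount bounded away from zero. For fixed $g,n,d$ only finitely many such insertions contribute, so the coefficients of these terms need not be small.
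\end{remark}

\subsection{Wall-crossing in all genera}

\begin{definition}[Elementary walls]
The stack $\XX$ is an {\em elementary wall} if every stabilizer acts on the fiber of $L=\det T\XX$ with finite kernel. In that case let $Y_\pm=\XX(L^{\pm1})$, and let $Z\subset\XX$ be the locus of infinite stabilizers. For $r\ge1$ let $Z_r$ be the complement of the zero section in $L^r|_Z$.
\end{definition}

By Luna's theorem $Z$ is smooth and is a $\C^\times$-gerbe over an orbifold $\ol Z$. The quotient $Y_+$ (resp.\ $Y_-$) is locally the set where the normal coordinates of positive (resp.\ negative) weight are not all zero. If $c>0$ is the sum of the weights along a component of $Z$, then $Z_r\to\ol Z$ is a $\mu_{rc}$-gerbe there. The quotient $Y_-$ may be empty. For each of $Y_+,Y_-,Z_1$ we use the Novikov variables $Q^{\bar d}q^{c_1\cdot d}$, where $c_1$ is its own first Chern class. We put $\deg Q=0$ and $\deg q=\deg z=1$.

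\begin{theorem}[Wall-crossing formula in all genera]\label{main}
Let $\XX$ be an elementary wall, and let $\tau$ be the formal even variable in $H(Y_+)$. There are a class $\tau^0\in q^{1/N}H^{<1}(Y_+)[q^{1/N}]$, an invertible change of variables $\tau\mapsto(\sigma_-,\sigma_Z)$, and an isometry
\[
R:H(Y_+)\to\big(H(Y_-)\oplus H(Z_1)\big)[[z]],
\]
all homogeneous and defined over $\C[q^{\pm1/N}][[Q,\tau]]$, such that
\begin{equation}\label{formula}
\Omega^{Y_+}_{\tau^0+\tau}=R^*\big(\Omega^{Y_-}_{\sigma_-}\oplus\Omega^{Z_1}_{\sigma_Z}\big)^{R1}.
\end{equation}
At each order in $Q,\tau$ both sides are finite sums. The map $R$ intertwines the quantum connections in the variables $\tau,Q,q$.
\end{theorem}

The data at $Q=\tau=0$ are given by classical integrals over the wall, see \eqref{residue} and \eqref{initial}. The remaining terms follow recursively from the genus zero theory of either side. Thus \eqref{formula} computes the Gromov-Witten classes of $Y_+$ from those of $Y_-$ and $Z_1$.

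\begin{example}
For $\XX=\C^k/\C^\times$ we have $Y_+=\P^{k-1}$, $Y_-=\emptyset$ and $Z_1=B\mu_k$. Then \eqref{formula} is Givental's expression for the theory of projective space in terms of $k$ points. Weights $(a_1,\dots,a_k,-b_1,\dots,-b_l)$ with $\sum a_i>\sum b_j$ give weighted flips over an arbitrary orbifold. The cases $l=0$ and $(l,b_1)=(1,1)$ are weighted projective bundles and weighted blow-ups.
\end{example}

We now allow any stabilizers. Suppose that $\XX\to X_0$ is an isomorphism over a dense open set. Call $\XX$ {\em crepant} if a power of $\det T\XX$ is pulled back from $X_0$. Call an orbifold $Y=\XX(L)$ {\em minimal} if either $\XX$ is crepant, or $K_Y$ is nef over $X_0$ and all twisted sectors of $Y$ have age at least one.

\begin{theorem}[Wall-crossing for arbitrary stabilizers]\label{general}
Suppose that $\XX\to X_0$ is an isomorphism over a dense open set. Let $L_0,\dots,L_m$, $m\ge1$, be line bundles with trivial product. Let $J$ be the set of $j$ for which $Y_j=\XX(L_j)$ is an orbifold, and suppose that one of these orbifolds is minimal.

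Then there are a compact connected Riemann surface $\Sigma$, points $o_j\in\Sigma$, a meromorphic function $\vartheta$ with a simple zero at each $o_j$, finitely many formal variables $\theta$, and a CohFT $\Xi$ over $\C(\Sigma)[[Q,\theta]]$ with the following property. For $j\in J$ the Laurent expansion $\Xi_j$ at $o_j$ satisfies
\begin{equation}\label{summand}
\Xi_j\oplus\Xi_j'=R_j^*\big(\Omega^{Y_j}_{\sigma_j}\big)^{e_j}
\end{equation}
over $\C((\vartheta))[[Q,\theta]]$, for some CohFT $\Xi'_j$, isometry $R_j$, vector $e_j$ and submersion $\theta\mapsto\sigma_j$. Whenever $Y_j$ is minimal, $\Xi_j'=0$. If $m=1$ and $J=\{0,1\}$, one can take $\Sigma=\P^1$.
\end{theorem}

In \eqref{summand} the Novikov variable is a constant character of $d$ times $Q^{\bar d}\vartheta^{A\cdot d}$, where $A$ is an ample combination of $L_j$ and $\omega$. The classes $\sigma_j$ and $e_j$ are power series in $\vartheta,Q,\theta$. The constant term of $\sigma_j$ is untwisted of degree at least two, and that of $e_j(0)$ is untwisted and invertible. So all sums are finite at each order. The condition on the product of the $L_j$ can always be met by adding a line bundle to the list.

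\begin{example}
Suppose that the slices along the wall are
\[
\big(\operatorname{Hom}(\C^a,\C^k)\oplus\operatorname{Hom}(\C^k,\C^b)\big)/GL_k,\qquad a\ge b\ge k\ge2,
\]
and that the two adjacent quotients are manifolds. The hypothesis of \eqref{gw} fails. By Theorem \ref{general}, the two theories agree if $a=b$, and one is a summand of the other if $a>b$. The theorem applies in the same way to every crepant birational wall, whatever its slice representations and orbifold loci.
\end{example}

\begin{remark}
\begin{enumerate}
\item Under the hypothesis of \cite{GW}, a wall is elementary if the sums of weights on its components all have the same strict sign, and crepant if they all vanish. Perturbing the path of polarizations by the canonical class separates components of different signs.
\item Two arbitrary orbifold quotients of $X$ need not satisfy that hypothesis. It holds after multiplying $X$ by a flag variety with a small generic polarization, by the argument of Lemma \ref{flagmaster}. This replaces the quotients by towers of projective bundles, to which Theorem \ref{main} again applies.
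\item We do not identify $\Xi'_j$ with the theory of a single orbifold. We also make no claim about convergence in $Q$, or about compatibility with Fourier-Mukai functors.
\end{enumerate}
\end{remark}

In genus zero, decompositions of quantum $D$-modules are due to Iritani-Koto \cite{IK} for projective bundles, to Iritani \cite{Ir3} for blow-ups, and to Gu-Yu-Yu \cite{GYY} for walls with weights $\pm1$ between smooth quotients. The genus zero crepant transformation conjecture \cite{CR} is proved for toric complete intersections in \cite{CIJ}, for ordinary flops in \cite{LLQW}, and for Grassmann flops in \cite{LSW}, \cite{PSW}. Results in higher genus cover simple flops \cite{ILLW}, toric stacks \cite{CI}, \cite{Ir2}, and toric bundles \cite{CGT}. Fan \cite{Fan} used localization on $\P(E\oplus\mO)$ to reconstruct the invariants of $\P(E)$.

The closest precedent for our method is \cite{OAI}. There Virasoro constraints are carried from a manifold to a projective bundle by continuation between the eigenvalues of Iritani's shift operator \cite{Ir1}. We use the same principle, together with stationary phase expansions in the manner of Brown \cite{Br} and Iritani \cite{Ir3}. The auxiliary flag variety is a familiar device, see for example \cite{Mo}.

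The further ingredient here is to build Thaddeus' master space from a high power of the line bundles. This makes it Fano, or weak Fano, over $X_0$. Its theory then depends polynomially on the relevant Novikov variables, and Galois conjugation permutes the contributions of the fixed components.

\section{Localization for circle actions}

\subsection{Graph sums}

Consider a Gromov-Witten theory at a bulk parameter $\sigma$, possibly equivariant or twisted. Its fundamental solution is
\[
M(z)\alpha=\alpha+\sum_i\Big\langle\!\Big\langle\alpha,\frac{\phi_i}{z-\psi}\Big\rangle\!\Big\rangle_0\,\phi^i .
\]
It satisfies $M^\dagger M=1$, $M1=1+\sigma/z+O(z^{-2})$, $z\partial_\phi M=M\circ(\phi\star)$, and the divisor equation. Put $U(z)=M(-z)^{-1}$. Let $\DD(u_1,\dots,u_n)\in H^*(\Mbar_{g,n})$ be the classes defined like $\Omega_\sigma$, but with descendant insertions $u_i(\psi)$. Comparison of cotangent lines \cite[Appendix 2]{CG} gives
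\begin{equation}\label{ancestor}
\DD(u_1,\dots,u_n)=\Omega_\sigma\big([Uu_1]_+(\psi_1),\dots,[Uu_n]_+(\psi_n)\big).
\end{equation}
Below, {\em small} means lying in the ideal with respect to which the coefficient ring is complete. Novikov variables and bulk parameters are small.

\begin{lemma}\label{graph}
Let $\Omega,\Omega'$ be two such theories, on $H$ and $H'$. Assume that $\Omega'$ has bulk parameter zero and nilpotent cotangent classes. Suppose that $\DD(u_1,\dots,u_n)$ is a sum over stable graphs with
\[
\sum_k\frac1{k!}\,\pi_*\DD'(\dots,t,\dots,t)
\]
at the vertices, $\ell(u_i)$ on the legs, and a symmetric element of $H'^{\otimes2}[[\psi,\psi']]$ on the edges. Here $t\in H'[[z]]$ is small, and $\ell$ is linear and agrees modulo small terms with a unital isomorphism $H\to H'$. Suppose that to each order there is a polynomial $f(z)\ne0$ such that $\ell(u)=\Delta(-z)u$ whenever $f$ divides $u$. Then there are a small class $\sigma$ and an isometry $R$ with
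\begin{equation}\label{pair}
\Omega=R^*(\Omega'_\sigma)^{R1},\qquad \Delta M=M'_\sigma R .
\end{equation}
\end{lemma}

\begin{proof}
Solve $[U'_\sigma(t-\sigma)]_+(0)=0$ for $\sigma$ by iteration. Put
\[
T=[U'_\sigma(t-\sigma)]_+,\qquad R(-z)\alpha=[U'_\sigma\ell(\alpha)]_+\quad(\alpha\in H).
\]
By \eqref{ancestor}, $\Omega$ is a graph sum with vertices $T\Omega'_\sigma$, legs $R(-\psi)$ and some edge term $E$. We identify $E$ and $T$ by testing against the classes $\Omega_{0,n}(\alpha,\beta,1,\dots,1)=(\alpha,\beta)$. Any fixed power of $\psi$, and any fixed class $\kappa_j$, is non-zero on $\Mbar_{0,n}$ for large $n$.

The restriction of the graph sum to a boundary divisor is glued with the kernel $\eta'^{-1}-(\psi+\psi')E$. By the gluing axiom for $\Omega$, it is also glued with $(R(-\psi)\otimes R(-\psi'))\eta^{-1}$. The test classes show that these kernels are equal. So $R$ is an isometry and $\Omega=R^*(T\Omega'_\sigma)$.

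It follows that $\Omega$ is a translate of $R^*(\Omega'_\sigma)^{R1}$ by some $\sum_{j\ge1}T_jz^j$ with $T_1$ small. Both theories have unit $1$. On $\Mbar_{0,3}$ this gives $\sum_{k\ge1}T_1^{\star k}=0$, so $T_1=0$. A first non-zero $T_j$ would add $(\alpha,T_j)\kappa_{j-1}$ to the part of degree $j-1$ of $\Omega_{0,n}(\alpha,1,\dots,1)$. So the translation vanishes, which proves the first identity.

Work to a fixed order, and take $u$ so divisible that $\ell(u)=\Delta(-z)u$ and no truncation occurs in $[Uu]_+$ or $[U'_\sigma\ell(u)]_+$. Comparing the graph sum with \eqref{ancestor} on the test classes gives $R(-z)Uu=U'_\sigma\Delta(-z)u$. This is the second identity.
\end{proof}

\subsection{The localization formula}

Let $\C^\times$ act on an orbifold $W$, with equivariant parameter $\lambda$. Put $\HH=H^*_{\C^\times}(IW)$, and let $\theta$ be the formal linear combination of a homogeneous $\C[\lambda]$-basis of its even part.

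Let $F$ be a fixed component, with normal bundle $\nu=\bigoplus\nu_\mu$ of weights $\mu\in\Q$. On a sector of $F$, let $x=\rho+\mu\lambda$ run over the equivariant Chern roots of $\nu$, with ages $f\in[0,1)$. Define
\[
\log\Delta_F=\sum_x\Big(\frac{x-x\log x}z+\big(f-\tfrac12\big)\log x-\sum_{k\ge2}\frac{B_k(f)}{k(k-1)}\Big(\frac zx\Big)^{k-1}\Big),
\]
where $B_k$ are the Bernoulli polynomials. This is Stirling's series for the product of the functions $\sqrt{2\pi}\,z^{f-1/2-x/z}/\Gamma(1-f+x/z)$. The next result extends formulas of \cite{Gi}, \cite{CGT}, \cite{OAI}.

\begin{proposition}\label{loc}
There are classes $\sigma_F\in H(F)$ and an isometry $R=\bigoplus R_F$ from $\HH$ to $\bigoplus H(F)[[z]]$ such that
\begin{equation}\label{loceq}
\Omega^W_\theta=R^*\bigoplus_F\big(\Omega^F_{\sigma_F}\big)^{R_F1},\qquad \Delta_F\,M^W|_F=M^F_{\sigma_F}R_F .
\end{equation}
They are series in $\theta$ and the Novikov variables. Their constant terms are given by $\Delta_F\alpha|_F=e^{\sigma_F/z}R_F\alpha$. Apart from the logarithmic scalar and divisor terms of $\sigma_F$, their coefficients lie in $\C[\lambda^{\pm1/N}]$.
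\end{proposition}

Here the coefficients of $M^W$, which are rational in $\lambda$ and $z$, are expanded at $z=0$.

\begin{proof}
Apply virtual localization \cite{GP}, \cite{CKL} to $\DD^W$. In a fixed stable map, consider the maximal connected subcurves that map to the fixed locus and are not contracted to points by stabilization to $\Mbar_{g,n}$. These form the vertices of a stable graph. The rest of the curve consists of rational trees of three kinds: trees joining two vertices, trees carrying one of the $n$ markings, and tails carrying none.

Each tree is attached by a cover of an orbit closure. So the attaching node has non-zero weight and persists in the fixed locus. The fixed virtual class and the virtual normal bundle therefore factor at that node, with smoothing factor $1/(-\psi-\psi')$. Summing the three kinds of trees gives a graph sum as in Lemma \ref{graph}. The second theory is that of the fixed locus, twisted by the inverse Euler class of $\nu$.

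To a fixed order, the cotangent class at a marking on a tree is killed by a polynomial whose roots are its possible weights. So $\Delta$ is restriction to the fixed locus, and \eqref{pair} holds for the twisted theories.

It remains to remove the twisting. The inverse Euler class is the product of $\prod(\mu\lambda)^{-\operatorname{rk}R\pi_*\nu_\mu}$ and $e^\Theta$, where
\[
\Theta=\sum_{\mu}\sum_{k\ge1}(-1)^k(k-1)!\,(\mu\lambda)^{-k}\operatorname{ch}_k(R\pi_*\nu_\mu).
\]
Write $\Delta_F=\Delta'\Delta''$, where $\log\Delta''$ consists of the terms with negative powers of $\lambda$. By Riemann-Roch the first factor rescales the sectors, the Novikov variables and the genus. This gives \eqref{pair} for $\Delta'$.

Let $\Omega^t$ be the theory twisted by $e^{t\Theta}$, and regard $1/\lambda$ as small. The Grothendieck-Riemann-Roch computation of Coates-Givental \cite{CG} and Tseng \cite{Ts} writes $\Theta$ as a sum of three terms: the push-forward of a descendant insertion at an extra marking, insertions at the given markings, and the push-forward of a bivector from the locus of nodes. On an input divisible by $z$, the effect at its marking is multiplication by $\log\Delta''(-z)$. A node that cuts off an unstable rational curve contributes to a tail or to a leg. The contribution to a leg vanishes on inputs divisible by a high power of $z$.

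So Lemma \ref{graph} applies, over the dual numbers, to $\Omega^{t+dt}$ and $\Omega^t$, with $\Delta=1+dt\log\Delta''$. Relations of the form \eqref{pair} compose. The infinitesimal changes are $O(1/\lambda)$ and polynomial in $t$ at each order, so they can be integrated from $t=0$ to $t=1$. By homogeneity, the resulting coefficients are Laurent polynomials in $\lambda^{1/N}$.
\end{proof}

The second identity in \eqref{loceq} shows that $R$ intertwines the quantum connections. Setting $z=0$ gives
\begin{equation}\label{ring}
R(0)(\phi\star\alpha)=(\partial_\phi\sigma)\star R(0)\alpha .
\end{equation}
Taking $\alpha=1$ shows that $\phi\mapsto\partial_\phi\sigma$ is bijective. It is therefore an isomorphism of the even quantum rings.

\subsection{Shift operators}

The action determines a central automorphism of the objects of $F$, acting on $\nu_\mu$ by $e^{2\pi i\mu}$. Multiplying monodromies by it gives a self-adjoint permutation $h$ of the sectors. Put
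\begin{equation}\label{shiftF}
S_F=\Delta_F^{-1}\,h\,e^{-z\partial_\lambda}\,\Delta_F=\prod_x\frac{\prod_{c\le0}(x+cz)}{\prod_{c\le-\mu}(x+cz)}\;h\,e^{-z\partial_\lambda}.
\end{equation}
Here $c\in-f+\Z$, and $f$ is the age on the target sector.

Let $E\to\P^1$ be the bundle with fiber $W$ obtained by clutching with the action. Each $F$ determines a section class of $E$. Let $\mathbf S$ act on the $F$-component as $S_F$ times the Novikov variable of that class. Write $\langle f,g\rangle$ for the equivariant pairing of $f(-z)$ and $g(z)$.

\begin{proposition}\label{shift}
The operators $(M^W)^{-1}\mathbf S^{\pm1}M^W$ have coefficients polynomial in $\lambda$ and $z$. Modulo $z$ they are quantum multiplications.
\end{proposition}

\begin{proof}
We follow \cite[Theorem 3.14]{Ir1}, which treats manifolds. The space $E$ carries a two-torus with parameters $\lambda,z$. Consider invariants of section classes with bulk parameter $\theta$ and insertions $\alpha,\beta$ in the fibers over $0$ and $\infty$. They are polynomial in $\lambda,z$ by properness.

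A fixed map consists of trees in these two fibers and a section over a point of some $F$. The section is stacky at most at $0$ and $\infty$, with monodromies that are inverse up to $h$. Such sections are parametrized by $IF$. The cohomology of the normal line with root $x$ on such a section has Euler class $\prod_{c\le-\mu}(x+cz)/\prod_{c<0}(x+cz)$. The trees sum to $M^W(-z)$ and to $M^W(z)$ at $\lambda-z$. So the invariant equals $\langle M^W\alpha,\mathbf SM^W\beta\rangle$.

Since $M^W$ is unitary, the first claim follows for $\mathbf S$. The inverse action gives it for $\mathbf S^{-1}$. The argument allows odd bulk parameters, so both operators commute with every $z\partial_\phi+\phi\star$. This gives the second claim.
\end{proof}

\subsection{Change of coefficients}

Suppose now that all targets map invariantly to $X_0$. We call $Q=\theta=0$ the {\em origin}, and mark values there by a superscript $0$. Curves contracted in $X_0$ still contribute at the origin. Put $\ol M=(M^0)^{-1}M$.

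Let $\partial$ multiply a monomial by the sum of its $\omega$-degree and its degree in $\theta$. Then
\[
z\partial\ol M+\omega\ol M=\ol M\circ(\omega+\partial\sigma)\star .
\]
At the origin $\omega\star$ is the nilpotent operator $\omega\cup$. So the equation is solved in order $n>0$ by inverting $nz+\operatorname{ad}\omega$. Hence each coefficient of $\ol M$ is a polynomial in $1/z$, over any $\C$-algebra containing the coefficients of $(\omega+\partial\sigma)\star$. Moreover $\ol M=1+O(1/z)$ and $\ol M1=1+(\sigma-\sigma^0)/z+\cdots$. The identity \eqref{loceq} gives $R_F^0\ol M^W=\ol M^FR_F$.

\begin{lemma}\label{rigid}
Suppose that $R^0\ol M=\ol M'R$ and $R^0R^{0\dagger}=1$, with $R$ regular at $z=0$. If $\ol M$ and $R^0$ are defined over a ring $A$, then so are $\ol M'$, $R$ and $\sigma'-\sigma'^0$. If two such maps $R_1,R_2$ with the same source satisfy $R_1R_2^\dagger=0$ at the origin, then they do so everywhere.
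\end{lemma}

\begin{proof}
In order $n$, the equation expresses $\ol M'_n+R_nR^{0\dagger}$ through $\ol M$ and terms of lower order. Its polar part is $\ol M_n'$, and then the equation gives $R_n$. For the last claim, $R_1R_2^\dagger=\ol M_1^{-1}R_1^0R_2^{0\dagger}\ol M_2$.
\end{proof}

\begin{remark}\label{split}
A free summand of $H[[z]]$ with invertible Gram matrix $g(z)$ has a basis whose Gram matrix is independent of $z$: multiply by $(g(0)^{-1}g(z))^{-1/2}$. Choose such bases for the summand and for its orthogonal complement, and let $R$ be the resulting isometry to $H[[z]]$. We say that the summand {\em splits off} from $\Omega$ if $R^*\Omega$ is a direct sum. This property does not depend on the bases, and the CohFT on the summand does not depend on the basis of the complement. The property is expressed by polynomial identities among the coefficients. So it can be checked after any embedding of the coefficient field.
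\end{remark}

\section{Wall-crossing for Gromov-Witten classes}

In this section $\XX$ is an elementary wall and $L=\det T\XX$. We prove Theorem \ref{main}.

\subsection{A relatively Fano master space}

Let $N_0$ be a common multiple of the orders of the finite stabilizers of $\XX$ and of the stabilizers of $Z_1$. Let $r$ be a large multiple of $N_0$. Compactify the punctured bundle $(L^r)^\times\to\XX$ by sections $P_\pm$ with normal bundles $L^{\pm r}$. Let $W$ be the semistable locus of $\mO(P_++P_-)$ relative to $X_0$. The description of $Y_\pm$ in slices shows that
\[
W=Y_+\sqcup(L^r)^\times\sqcup Y_-,\qquad Y_\pm\subset P_\pm .
\]
All stabilizers are finite, so $W$ is an orbifold.

Let $\C^\times$ scale the fibers, with normal weight $\pm1$ along $Y_\pm$. The fixed locus is $Y_+\sqcup Z_r\sqcup Y_-$. Let $D_\pm$ be the equivariant classes of $Y_\pm$, and put
\[
p=\lambda-D_++D_-=-r\,c_1(L).
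\]
On $Z_r$ we have $p=\lambda$. So the normal weights there are $O(1/r)$ and have sum $-1/r$.

For a curve class $\beta$ let $k_\pm=D_\pm\cdot\beta$. These are integers, since stabilizers act trivially on $\mO(Y_\pm)$. We use the Novikov variables $Q^{\bar\beta}a^{k_+}b^{k_-}$. As $c_1(W)=c_1(L)+D_++D_-$,
\[
\deg a=1+1/r,\qquad\deg b=1-1/r .
\]

\begin{lemma}\label{poly}
The theory $\Omega^W_\theta$ is defined over $\C[\lambda,a^{\pm1},b^{\pm1}][[Q,\theta]]$, and at the origin over $\C[\lambda,a,b]$.
\end{lemma}

\begin{proof}
An irreducible curve not contained in $Y_\pm$ has $k_\pm\ge0$, and $\pm rL+N\omega$ is ample on $Y_\pm$. So $k_\pm\ge-N\omega\cdot\beta$ for effective $\beta$. For fixed genus and insertions, a non-zero equivariant class has $c_1(W)\cdot\beta$ bounded above. Thus $k_\pm$ are bounded once $\bar\beta$ is fixed. Finally, $D_++D_-+N\omega$ is ample.
\end{proof}

We also need the theorem of Tang and Tseng on banded gerbes \cite[Theorem 1.1]{TT}. For a $\mu_w$-gerbe over $\ol Z$, the theory is a direct sum over the characters $\chi$ of $\mu_w$. The $\chi$-summand is $w^{2g-2}$ times the theory of $\ol Z$ twisted by the flat $U(1)$-gerbe induced by $\chi$. Their proof computes the push-forward of the virtual class, so it applies to classes on $\Mbar_{g,n}$.

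On a component of $Z_r$ the summands are the eigenspaces of $h$, and we identify $\chi$ with the eigenvalue. The gerbe $Z_r$ is induced from $Z_1$ by the inclusion $\mu_c\subset\mu_{rc}$. Hence
\begin{equation}\label{gerbe}
\text{the $\chi$-summand of $\Omega^{Z_r}$ is the $\chi^r$-summand of $\Omega^{Z_1}$,}
\end{equation}
up to a scalar that we absorb into $R$. In particular $\dim H(Z_r)=r\dim H(Z_1)$.

\subsection{The fixed point contributions}

Throughout this subsection we work at the origin. Let $S=S_{Z_r}$. The normalized shift operator $S_+$ acts on the three fixed loci by
\[
D_+e^{-z\partial_\lambda}\ \text{ on }Y_+,\qquad aS\ \text{ on }Z_r,\qquad ab\,(D_-+z)^{-1}e^{-z\partial_\lambda}\ \text{ on }Y_- .
\]
Put $S_-=ab\,S_+^{-1}$. Both operators have degree one. By Proposition \ref{shift}, conjugation by $M^W$ makes them operators on $\HH[z,a,b]$, which we denote by the same letters. The same conjugation takes $za\partial_a+D_+$ and $zb\partial_b+D_-$ to
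\[
\nabla_+=za\partial_a+D_+\star,\qquad\nabla_-=zb\partial_b+D_-\star .
\]
We have $[\nabla_\pm,S_\pm]=zS_\pm$, and all other pairs of these operators commute.

Modulo $z$, the determinant of $S_+$ divides a power of $ab$ in $\C[\lambda,a,b]$. Therefore
\begin{equation}\label{det}
\det S_+|_{z=0}\ \text{ is independent of }\lambda .
\end{equation}
If $Y_-$ is empty, we set $b=0$ from now on and omit everything that refers to $Y_-$.

\begin{lemma}\label{seidel}
For $r$ large, $S_\pm\equiv D_\pm\star$ modulo $z$.
\end{lemma}

\begin{proof}
By Proposition \ref{shift} it suffices to compute $S_\pm1$ at $z=0$. For reasons of degree it equals $D_\pm+bv$ with $\deg v=1/r$.

Introduce a grading by $\Q/\Z$, in which $a$ and $b$ have degrees $1/r$ and $-1/r$, and a sector has degree equal to the age of $L$. Riemann-Roch shows that $M^W$ preserves this grading. So do the shift operators, since $h$ acts on $L$ by $e^{-2\pi i/r}$. Hence $v$ lies in sectors on which $L$ has age $1/r$.

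As $r>N_0$, such a sector lies in $Z_r$, and its monodromy is $h^{-1}g$ with $g^{N_0}=1$. If $Y_-$ is non-empty then it is dense in $\XX$, so every component of $Z$ has normal weights of both signs. A weight $\mu>0$ contributes at least $1/N_0-\mu$ to the age of the sector. This exceeds $1/r$ for large $r$, so $v=0$.
\end{proof}

Let $V\subset\HH$ be the space of classes whose restrictions to $IY_\pm$ do not depend on $\lambda$. The total space of the normal bundle of $IY_\pm$ is open in $IW$ and has pure cohomology. So restriction to $IY_\pm$ is surjective, and by equivariant formality it is also surjective equivariantly. Division with remainder by $D_\pm$ gives
\begin{equation}\label{division}
\HH=V\oplus i_{+*}H(Y_+)[\lambda]\oplus i_{-*}H(Y_-)[\lambda],
\end{equation}
where $i_\pm$ are the inclusions. It also shows that $V\to H(Y_\pm)$ is onto.

\begin{lemma}\label{kernel}
For $\gamma\in V$ there is a unique $m_\gamma\in\HH[z,a,b]$, congruent to $\gamma$ modulo $(a,b)$, with $\nabla_\pm m_\gamma=S_\pm m_\gamma$. These elements generate $\HH[z,a,b]$ under $z,a,b,\nabla_\pm$.
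\end{lemma}

\begin{proof}
By Lemma \ref{seidel}, the commuting operators $\delta_\pm=(\nabla_\pm-S_\pm)/z$ act on each graded piece of $\HH[z,a,b]$. These pieces are finite-dimensional.

Modulo $(a,b)$, the operator $\delta_+$ kills the first and third summands of \eqref{division}. On the second it acts by
\[
f(D_+)\mapsto\big(D_+f(D_+)-(D_+-z)f(D_+-z)\big)/z,
\]
which is triangular with eigenvalues $1,2,3,\dots$. The operator $\delta_-$ is similar. Multiplication by $a^kb^l$ adds $k+l$ to the eigenvalues of $\delta_++\delta_-$. So the generalized kernel of $\delta_++\delta_-$ maps isomorphically to $V[z]$. It is preserved by $\delta_\pm$, and they vanish on it because they vanish on $V[z]$. This gives $m_\gamma$.

We have $S_\pm^km_\gamma=\prod_{j=0}^{k-1}(\nabla_\pm-jz)\,m_\gamma$. By \eqref{division}, these elements span $\HH[z]$ over $\C[z]$ modulo $(a,b)$. The graded Nakayama lemma finishes the proof.
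\end{proof}

Note that $m_1=1$. Put $f_\gamma=M^Wm_\gamma$.

\begin{lemma}\label{restrict}
There are $I^\pm_{\gamma,n}\in H(Y_\pm)[z^{\pm1}]$, with $I^\pm_{\gamma,0}=\gamma|_{Y_\pm}$, such that
\[
f_\gamma|_{Z_r}=\exp\Big(\frac{aS+bS^{-1}}z\Big)\gamma,\qquad
f_\gamma|_{Y_+}=\sum_{n,l\ge0}\frac{a^n(ab)^l\,I^+_{\gamma,n}}{l!\,z^l\prod_{j=1}^{n+l}(D_++jz)} .
\]
The same formula holds on $Y_-$, with $b^n,D_-,I^-$ in place of $a^n,D_+,I^+$. For $n\ge1$ and $\gamma'\in V$,
\begin{equation}\label{residue}
(\gamma'|_{Y_\pm},I^\pm_{\gamma,n})=\mp\Res_{\lambda=0}\langle\gamma',S^{\pm n}\gamma\rangle_{Z_r},
\end{equation}
where the subscript denotes the contribution of $Z_r$ to the localized pairing.
\end{lemma}

\begin{proof}
On $Z_r$ the equations of Lemma \ref{kernel} read $z\partial_af=Sf$ and $z\partial_bf=S^{-1}f$. On $Y_+$ at $b=0$, the coefficient $f_n$ of $a^n$ satisfies $(D_++nz)f_n(\lambda)=D_+f_n(\lambda-z)$. So $f_n\prod_{j=1}^n(D_++jz)$ is rational and periodic in $\lambda$, hence independent of $\lambda$. The second equation then gives the dependence on $b$. The case of $Y_-$ is symmetric.

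The pairing $\langle f_{\gamma'},f_\gamma\rangle$ is polynomial in $\lambda$. Take its coefficient of $a^nb^0$, and then the residue at $\lambda=-nz$. The locus $Y_-$ contributes nothing, and $Y_+$ contributes $(\gamma',I^+_{\gamma,n})/(n!(-z)^n)$. With $\Phi(\lambda)=\langle\gamma',S^n\gamma\rangle_{Z_r}$, the term from $Z_r$ is
\[
\sum_{k+k'=n}\frac{\Phi(\lambda+k'z)}{k!\,k'!\,z^k(-z)^{k'}} .
\]
By \eqref{shiftF} the poles of $\Phi$ lie in $[0,n]z$. So only $k'=n$ contributes to the residue, and this proves \eqref{residue} for $Y_+$. For $Y_-$ use the coefficient of $a^0b^n$ and the residue at $\lambda=nz$.
\end{proof}

We now write these series as formal stationary phase integrals. Such integrals may be differentiated in parameters and integrated by parts. The critical points will be roots $s$ of
\begin{equation}\label{curve}
as-b/s+Cs^{-r}=\lambda
\end{equation}
for certain constants $C$. The roots attached to the fixed components are as follows, with congruences taken modulo $(a,b)$.
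\begin{itemize}
\item For $Y_+$, take $C=0$ and $as\equiv\lambda$.
\item For $Y_-$, take $C=0$ and $b/s\equiv-\lambda$.
\item For the $\chi$-summand of a component of $Z_r$, take $C=(\chi C_0)^r$ and $s\equiv\chi C_0\lambda^{-1/r}$. Here $C_0=\prod_x\mu^\mu$.
\end{itemize}
In each case $\deg s=-1/r$. We put
\[
\eps=(as+b/s)^{-1},\qquad u=as\eps,\qquad\xi=Cs^{-r},
\]
\[
A_\pm=\C[u][[\eps,s^{\mp1}]],\qquad A_Z=\C[u,\eps,s^{\pm1/N},(1-r\eps\xi)^{\pm1/2}].
\]

\begin{proposition}\label{contrib}
Absorb the scalar and logarithmic terms of $\sigma_F^0$ as in Remark \ref{finite}, and call the remainder $\sigma'_F$.
\begin{enumerate}
\item On $Y_\pm$ the Novikov variable becomes $Q^{\bar d}s^{p\cdot d}$. The classes $\sigma'_F$ and $\eps^{-1/2}R^0_Fm_\gamma$ are defined over $A_\pm$. Modulo $(\eps,s^{\mp1})$ they equal $0$ and $\gamma|_F$. On $Y_-$ their coefficients are polynomials, $\sigma'_F$ lies in degrees greater than one, and $\eps^{-1/2}R_F^0(0)1-1$ lies in positive degrees.
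\item On a summand of $Z_r$ the Novikov variable becomes $Q^{\bar d}\prod_\mu(\mu\xi)^{-\nu_\mu\cdot d}$. The classes $\sigma'_F$ and $\eps^{-1/2}R^0_Fm_\gamma$ are defined over $A_Z$. The class $\sigma'_F$ comes from untwisted classes of degree at least two. The class $\eps^{-1/2}R^0_F(0)1$ is a unit of $A_Z$ plus terms of positive degree.
\item On the summand of $Y_-$, and on each summand of $Z_r$, the only eigenvalue of $D_+\star$ is $as$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Hankel's formula gives $\Delta_{Y_+}=\int e^{(w-D_+\log w)/z}\,d\log w$. By integration by parts, inserting $w^{-k}$ divides this by $\prod_{j=1}^k(D_++jz)$. Since $D_+=\lambda-p$ on $Y_+$, Lemma \ref{restrict} gives
\[
\Delta_{Y_+}f_\gamma|_{Y_+}=\int e^{(w+ab/w-\lambda\log w)/z}\,w^{p/z}\sum_n(a/w)^nI^+_{\gamma,n}\;d\log w .
\]
The critical point is $w=as$. The Hessian in $\log w$ is $1/\eps$, and the higher derivatives lie in $\eps^{-1}\C[u]$. If $\Phi_0$ is the critical value, the integral is therefore
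\[
e^{\Phi_0/z}(as)^{p/z}\,\eps^{1/2}\Big(\sum_ns^{-n}I^+_{\gamma,n}+O(\eps)\Big).
\]
The bracket is defined over $\C[u,z^{\pm1}][[\eps,s^{-1}]]$.

Let $\gamma$ run over lifts of a basis of $H(Y_+)$. The brackets form a matrix congruent to $1$. It factors uniquely over this ring as $1+O(1/z)$ times a matrix regular in $z$. By uniqueness this is the factorization \eqref{loceq}, and the claims for $Y_+$ follow.

The case of $Y_-$ is symmetric. There $\eps$ and $s$ both have negative degree, so homogeneity gives the additional claims.

(2) Let $g(\lambda)$ be the $\chi$-component of $\Delta_{Z_r}\gamma$. We claim that the $\chi$-component of $\Delta_{Z_r}f_\gamma$ is
\begin{equation}\label{double}
\iint\exp\Big(\frac{aw+b/w+(\zeta-\lambda)\log(w/\chi)}z\Big)\,g(\zeta)\,d\zeta\,d\log w .
\end{equation}
At $a=b=0$ this is Fourier inversion, which also fixes the normalization. On both sides $z\partial_a$ acts as $\chi e^{-z\partial_\lambda}$, and $z\partial_b$ acts as its inverse. The claim follows.

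Write $g(\zeta)$ as $e^{(\varphi+\varphi_1)/z}$ times a power series in $z$. Here $\varphi=\sum_x(\mu\zeta-\mu\zeta\log\mu\zeta)$, and $\varphi_1$ is a nilpotent untwisted class whose divisor part is $-\sum c_1(\nu_\mu)\log\mu\zeta$. The critical point of the scalar phase is $(w,\zeta)=(s,\xi)$.

Substitute $w=s\exp(\eps^{1/2}v)$. The Hessian in $(v,\zeta)$ is then
\[
\begin{pmatrix}1&\eps^{1/2}\\ \eps^{1/2}&1/(r\xi)\end{pmatrix},
\]
whose determinant is a unit of $A_Z$. The higher Taylor coefficients lie in $A_Z[\eps^{1/2}]$. Include $\varphi_1$ in the phase, which moves the critical point by a nilpotent amount. Then \eqref{double} is $\eps^{1/2}e^{\sigma/z}$ times a power series in $z$, where $\sigma$ is the critical value. Only even powers of $\eps^{1/2}$ occur in this series and in $\sigma$, by the symmetry $v\mapsto-v$. So $\sigma$ and the series have the form stated in (2).

The property of being $e^{\sigma/z}$ times a power series is preserved by $za\partial_a$ and $zb\partial_b$. By Lemma \ref{kernel} it holds for $\Delta_{Z_r}M^Wm$ for every $m$. So $e^{-\sigma/z}M^F_{\sigma^0_F}$ is regular in $z$. It also has the form $1+O(1/z)$, so it equals $1$, and $\sigma=\sigma_F^0$.

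(3) By \eqref{loceq},
\begin{equation}\label{inter}
R_F^0\nabla_+=\big(za\partial_a+(D_+|_F+a\partial_a\sigma_F^0)\star\big)R_F^0,
\end{equation}
and similarly for $\nabla_-$. The scalar part of $D_+|_F+a\partial_a\sigma^0_F$ is the derivative of the critical value, which is $as$. The rest has positive degree. It acts nilpotently, because at these points the quantum product does not lower degrees.
\end{proof}

\subsection{Proof of the wall-crossing formula}

Let $K$ be an algebraic closure of the fraction field of $\C((\lambda^{-1/N}))[[a,b]]$. After the logarithmic terms are absorbed, Proposition \ref{loc} holds over $K[[Q,\theta]]$.

For each non-zero constant $C$ that occurs above, fix an $r$-th root $C^{1/r}$. Let $H_C$ be the sum of those summands of $H(Z_r)$ for which $\chi C_0=C^{1/r}$. Put $H_0=H(Y_-)$. By \eqref{gerbe},
\[
\textstyle\bigoplus_CH_C=H(Y_-)\oplus H(Z_1).
\]
Write $s_C,\sigma_C,R_C$ and $\Theta_C=(\Omega^C_{\sigma_C})^{R_C1}$ for the data attached to $H_C$. Write $s,\eps,u,\sigma_+,R_+$ for those attached to $Y_+$.

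\smallskip\noindent{\em Step 1: the summands are algebraic.}
Let $K_C\subset K$ be the field generated by $a$, $b$, $s_C^{1/N}$, and the square roots of $\eps_C$ and $1-r\eps_C\xi_C$. It is a finite extension of $\C(\lambda,a,b)$. By Proposition \ref{contrib}, the vectors $R_C^0m_\gamma$ are defined over $K_C$. By \eqref{inter} and Lemma \ref{kernel}, so is $R_C^0$. By Lemmas \ref{poly} and \ref{rigid}, so are $R_C$ and $\sigma_C-\sigma_C^0$.

Each coefficient of $\Theta_C$ is a finite sum. For $C\ne0$ this follows from Remark \ref{finite}, since $\omega$ is ample on $Z_r$. For $C=0$, the class $K_{Y_-}+N\omega$ is ample. So for fixed $\bar d$, the amount $K_{Y_-}\cdot d$ that $d$ adds to the degree on $\Mbar_{g,n}$ exceeds any bound for all but finitely many $d$. Thus $\Theta_C$ is defined over $K_C$. By Remark \ref{split} it splits off from $\Omega^W_\theta$ over $K_C$.

\smallskip\noindent{\em Step 2: conjugation.}
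Equation \eqref{curve} is linear in $\lambda$, and so is irreducible over $\C(\lambda,a,b)$. It has a root $se^{v}$, where $v\in\eps A_+$ solves
\begin{equation}\label{nearby}
u(e^v-1)-(1-u)(e^{-v}-1)+\eps Cs^{-r}e^{-rv}=0 .
\end{equation}
Choose an embedding $\iota_C:K_C\to K$ over $\C(\lambda,a,b)$ with $\iota_C(s_C)=se^v$. It fixes $\Omega^W_\theta$ and $\ol M^W$, and it commutes with $a\partial_a$. So $\iota_CR_C$ also defines a summand that splits off, with theory $\iota_C\Theta_C$.

On this summand $D_+\star$ has the eigenvalue $ase^v\equiv\lambda$. These eigenvalues are distinct for distinct $C$. They also differ from the eigenvalues on the original summands of $Y_-$ and $Z_r$, which vanish modulo $(a,b)$.

Suppose that $R_1,R_2$ define two summands with disjoint spectra. By \eqref{inter}, the lowest coefficient in $z$ of $R_1^0R_2^{0\dagger}$ intertwines two matrices with disjoint spectra, so it is zero. By Lemma \ref{rigid} the two summands are orthogonal. Hence
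\[
R=\Big(\bigoplus_C\iota_CR_C\Big)R_+^\dagger\quad\text{satisfies}\quad RR_+=\bigoplus_C\iota_CR_C,\qquad RR^\dagger=1 .
\]

By Lemma \ref{seidel} and Proposition \ref{contrib}(3), the term of $\det S_+|_{z=0}$ of lowest order in $(a,b)$ contains $\lambda$ to the power
\[
\dim H(Y_+)-\dim H(Y_-)-\tfrac1r\dim H(Z_r).
\]
This vanishes by \eqref{det}. So $R$ is an isometry. Comparing the two splittings of $\Omega^W_\theta$ gives
\begin{equation}\label{before}
\big(\Omega^{Y_+}_{\sigma_+}\big)^{e}=R^*\Big(\bigoplus_C\Omega^C_{\iota_C\sigma_C}\Big)^{Re},\qquad R^0\,\ol M^{Y_+}=\Big(\bigoplus_C\iota_C\ol M^C\Big)R ,
\end{equation}
where $e=R_+1$, and $\iota_C$ is also applied to the Novikov variables.

\smallskip\noindent{\em Step 3: the limit $\eps\to0$.}
By \eqref{ring} we may substitute for $\theta$ a series in $Q,\tau$, without constant term, such that $\sigma_+=\sigma_+^0+\tau$. We then replace $e$ in \eqref{before} by $\eps^{-1/2}e^0$. This amounts to a translation that vanishes at the origin, followed by a rescaling, applied to both sides.

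Let $B=A_+[s^{\pm1/N}]$. By \eqref{nearby}, the map $\iota_C$ sends the polynomial coefficients in Proposition \ref{contrib}(1) and (2) into $B$. Also $\iota_C(\eps_C^{1/2})/\eps^{1/2}$ is a unit of $B$. The vectors $\eps^{-1/2}R_+^0m_\gamma$ contain a basis over $A_+[[z]]$. Hence $R^0$ is defined over $B$. By Lemma \ref{rigid}, so are $R$ and the parameters $\iota_C\sigma_C$.

The left side of \eqref{before} converges in $B$ at each order in $Q,\tau$, and the right side is a finite sum. So we may set $\eps=0$ and $u=1$. Put $q=s^{-r}$.

Since $z$ and $q$ have positive degree, $e$ becomes $1$. Likewise $\sigma'_{Y_+}$ becomes a polynomial $\tau^0$ of the stated form, and the left side becomes a finite sum. The Novikov variables become $Q^{\bar d}q^{c_1\cdot d}$. On each summand of $Z_1$ there is an additional constant character, which we regard as a divisor term of $\sigma_Z$. This is \eqref{formula}.

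\smallskip\noindent{\em Step 4: the initial conditions.}
At $\eps=0$, after removing a common scalar exponential, the integrals in Proposition \ref{contrib} reduce to
\begin{equation}\label{initial}
I^\pm_\gamma=s^{p/z}\sum_{n\ge0}s^{\mp n}I^\pm_{\gamma,n},\qquad I^\chi_\gamma=\int(s/\chi)^{\zeta/z}g(\zeta)\,d\zeta .
\end{equation}
Their Birkhoff factorizations give the base points, together with regular parts $\kappa_\pm(\gamma)$ and $\kappa_\chi(\gamma)$. For suitable branches of the roots, $R^0$ sends $\kappa_+(\gamma)$ to $(\kappa_-(\gamma),(\kappa_\chi(\gamma))_\chi)$. These data are homogeneous, so they are defined over $\C[q^{\pm1/N}]$. Lemma \ref{rigid} extends both properties to all orders.

The second identity in \eqref{before} shows that $R$ intertwines the connections in $\tau$ and $Q$. The change of variables is then invertible by \eqref{ring}. By \eqref{residue}, each function in \eqref{initial} satisfies $zs\partial_sI_\gamma=I_{p\gamma}$. So $R^0$ intertwines the connections in $q$, and by \eqref{before} so does $R$. This completes the proof of Theorem \ref{main}. \qed

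\begin{remark}\label{bundle}
Let $\XX=E/\C^\times$, where $E$ is a vector bundle of rank $c$ over an orbifold $Y$. Then $Y_+=\P(E)$ and $Y_-=\emptyset$, and $Z_1$ is the gerbe of $c$-th roots of a line bundle on $Y$. The holonomy defining the $\chi$-summand is $\chi$ raised to the degree of that line bundle minus the sum of its ages. After rescaling the sectors and the Novikov variables by roots of unity, each of the $c$ summands is therefore the theory of $Y$. By \eqref{residue} and \eqref{initial}, $R^0$ preserves the decomposition by sectors of $Y$, and $\tau^0$ is a scalar.
\end{remark}

\section{Crepant transformations and minimal quotients}

In this section we prove Theorem \ref{general}.

\subsection{A master space for arbitrary stabilizers}

Embed $G$ in $SL_n$, and consider the associated vector bundle on $\XX$. Let $\mathfrak F_i\to\XX$ be its bundle of partial flags of dimensions $1,\dots,i$, with relative anticanonical class $\kappa_i$. Let $P\to\XX$ be the split $\P^m$-bundle whose hyperplane class $x$ restricts to $rL_j$ on the $j$-th coordinate section. Put $\mathfrak P=P\times_\XX\mathfrak F_{n-1}$, and
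\[
A_n=c_1(\mathfrak P)=(m+1)x+c_1(\XX)+\kappa_{n-1},\qquad A_i=A_{i+1}+\eta_i\kappa_i\quad(1\le i<n).
\]
We take $r$ large and divisible. We then choose positive rational numbers $\eta_{n-1},\dots,\eta_1$ successively small and generic. Let $W\subset\mathfrak P$ be the $A_1$-semistable locus relative to $X_0$. Let $\C^\times$ act on $P$ so that $x$ has weight $j$ on the $j$-th section.

\begin{lemma}\label{flagmaster}
\begin{enumerate}
\item $W$ is an orbifold.
\item After adding multiples of $\omega$, the classes $x$, $c_1(W)-x$ and $A_n,\dots,A_2$ are nef on $W$, and $A_1$ is ample.
\item For $j\in J$, the flag bundle $F^j=\mathfrak F_{n-1}|_{Y_j}$ is a fixed component of $W$. A connected curve that meets $F^j$ and has degree zero on $x$ and $\omega$ lies in a fiber of $F^j\to Y_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The stabilizer of a closed semistable orbit is reductive and fixes a flag. So its identity component is a torus, on which $A_1$ has weight zero. Up to conjugacy there are finitely many possibilities for this torus and for the weights of the classes involved. If the torus is non-trivial, then some $\kappa_i$ has non-zero weight on it, because the $\kappa_i$ span the rational weight space of $SL_n$. A generic choice of the $\eta_i$ excludes this. So stable=semistable.

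(2) Consider the bundle $P$ for $r=1$. The semistable locus of $tx+c_1(\XX)+\kappa_{n-1}$ is independent of $t\gg0$, and it maps into the $x$-semistable locus of $P$. The $r$-th power map is finite and pulls $x$ back to $rx$. So for large $r$ the classes $A_n$ and $A_n-x$ have the same semistable locus, and it lies over that of $x$. For small $\eta_i$ the semistable loci of $A_n,\dots,A_1$ decrease. Thus each class in the list is pulled back from a relatively ample class on a git quotient over $X_0$.

(3) The points of $Y_j$ in the $j$-th section are $x$-stable. So $W$ meets the preimage of that section in $F^j$. The map from $W$ to the git quotient of $P$ by $x$ contracts the curve, and its fibers over $Y_j$ are those of $F^j\to Y_j$.
\end{proof}

Add a large multiple of $\omega$ to $x$, and choose $N$ so that $Nx$ has integral degrees. Let $\kk$ be the field of Hahn series over $\C$ in rational powers of $y_1,\dots,y_n$. The order is lexicographic, with $y_n\ll y_{n-1}\ll\dots\ll y_1\ll1$. This field is algebraically closed. Call an element of positive valuation {\em infinitesimal}. By Neumann's lemma, any formal power series over $\C$ can be evaluated at finitely many infinitesimals.

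Set $\lambda=1$ and use the Novikov variables
\[
Q^{\bar\beta}\,\vartheta^{Nx\cdot\beta}\,y_n^{c_1(W)\cdot\beta}\prod_{i<n}y_i^{\kappa_i\cdot\beta}.
\]
The order on the monomials in the $y_i$ is the lexicographic order on $(A_n\cdot\beta,\dots,A_1\cdot\beta)$. For fixed $\bar\beta$ these numbers are bounded below and have bounded denominators. So the monomials are well ordered, and each comes from finitely many classes. Proposition \ref{loc} therefore holds over $\kk[[\vartheta,Q,\theta]]$.

For fixed genus and insertions, $c_1(W)\cdot\beta$ is bounded above. By Lemma \ref{flagmaster}(2), $x\cdot\beta$ is then bounded for fixed $\bar\beta$. Hence
\begin{equation}\label{polytwo}
\Omega^W_\theta\ \text{ is defined over }\ \kk[\vartheta][[Q,\theta]].
\end{equation}

\subsection{Flag bundles}

Let $\mm=(\vartheta,Q,\theta)$.

\begin{proposition}\label{flag}
Let $j\in J$. The summand of $\Omega^W_\theta$ attached to $F^j$ is the transform of a direct sum of theories $(\Omega^{Y_j}_\sigma)^e$, by an isometry over $\kk[[\vartheta,Q,\theta]]$ that intertwines the connections in $\theta$. In each of these theories:
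\begin{enumerate}
\item the Novikov variable is $Q^{\bar d}\vartheta^{Nx\cdot d}$ times a character with values in $\kk^\times$;
\item modulo $\mm$, the classes $\sigma$ and $e(0)$ are untwisted, and $e(0)$ is invertible;
\item if $\XX$ is crepant, then $\sigma^0$ lies in sectors of integral age.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $Y=Y_j$, $F_i=\mathfrak F_i|_Y$ and $q_i=y_i\cdots y_n$. We descend the tower of projective bundles $F_{n-1}\to\dots\to F_0=Y$. At level $i\ge1$ we maintain the following conditions on each theory $(\Omega^{F_i}_\sigma)^e$.
\begin{itemize}
\item The Novikov variable is $q_i^{c_1(F_i)\cdot d}\prod_{l<i}y_l^{\kappa_l\cdot d}$, times a complex character, times a factor of the form (1) that depends only on the image of $d$ in $Y$.
\item Modulo $\mm$, the classes $\sigma$ and $e(0)$ are untwisted. After dropping the scalar part of $\sigma$ and dividing $e$ by a scalar, the classes $q_i^{\deg-1}\sigma$ and $q_i^{\deg}e(0)-1$ are infinitesimal.
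\end{itemize}
We postpone the assertion about sectors. The other conditions hold for $i=n-1$ by Proposition \ref{loc}.

Apply Theorem \ref{main} and Remark \ref{bundle} to $F_i\to F_{i-1}$, with $q$ a suitable constant multiple of $q_i$, and substitute $\tau=\sigma$. By homogeneity, each coefficient in that theorem is a power of $q$ times a series over $\C$ in $q^{\deg-1}\tau$ and the base variables. Over a fixed class of $Y$ the base variables form a well-ordered family, because $\kappa_{i-1}$ is relatively ample. They are infinitesimal for non-zero classes in the fibers over $Y$. So the substitution converges, and so does the translation defining $e$.

We obtain a direct sum of theories of $F_{i-1}$. Absorb the constant scalar and divisor terms of the new parameter $\sigma$. Modulo $\mm$, the class $q_i^{\deg-1}\sigma$ is then a constant class of degree at least two plus an infinitesimal. Up to a scalar, $q_i^{\deg}e(0)$ is $1$ plus a constant class of positive degree plus an infinitesimal. Since $q_{i-1}=y_{i-1}q_i$, the conditions hold at the next level. At $i=0$ we obtain (1) and the invertibility of $e(0)$.

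We turn to the sectors. At each step, including the initial localization, the new parameter and the isometry are obtained by Birkhoff factorization, from \eqref{loceq} or \eqref{before}. If the operator being factored preserves a decomposition into sectors, then so do its factors. The new $\sigma$ and $e$ then lie in the same part as $1$. The operators $\Delta_F$, and the maps $R^0$ of Remark \ref{bundle}, preserve the decomposition by sectors of $Y$. So we need only consider the fundamental solutions.

Modulo $\mm$, all curves that occur lie in fibers over $Y$, by Lemma \ref{flagmaster}(3). A rational curve in a fiber with at most two twisted markings has inverse monodromies in $Y$. So the fundamental solutions at untwisted parameters preserve the sectors of $Y$. This proves the postponed assertion, and (2).

If $\XX$ is crepant, then $\det T\XX$ has degree zero on all curves that occur at the origin. By Riemann-Roch its ages at the markings have integral sum. The same argument, applied to the decomposition by the age of $\det T\XX$, proves (3).
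\end{proof}

\subsection{Proof of invariance}

Let $\Sigma$ be the smooth completion of the irreducible curve
\[
\prod_{j=0}^m(x-j)=\vartheta^N,
\]
and let $o_j$ be the point $(x,\vartheta)=(j,0)$. If $m=1$ and $J=\{0,1\}$, then $2x$ is the sum of the two sections and a multiple of $\omega$. It has integral degrees because $r$ is divisible. In that case we take $N=2$, and $\Sigma$ is a conic.

Let $\mathcal A$ be the even equivariant quantum ring of $W$ at the origin, extended to $\kk(\Sigma)$ by \eqref{polytwo}. Over a dense open subset of $X_0$, the map $W\to X_0$ is smooth with fiber $\P^m\times\operatorname{Fl}_n$. Only curves in fibers contribute to $\mathcal A$. By base change for virtual classes, restriction to a general fiber is therefore a homomorphism of quantum rings.

The equation of $\Sigma$ is the relation in the equivariant quantum ring of $\P^m$. Choosing a $\kk$-valued character of the quantum ring of $\operatorname{Fl}_n$, we obtain a homomorphism
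\[
\phi:\mathcal A\to\kk(\Sigma).
\]
Let $\mathfrak e$ be the idempotent of the corresponding local factor. Its residue field is $\kk(\Sigma)$, so it remains primitive in every field extension. By Hensel's lemma it lifts uniquely to an idempotent over $\kk(\Sigma)[[Q,\theta]]$.

Expand at $o_j$, for $j\in J$. By \eqref{ring} and Propositions \ref{loc} and \ref{flag}, the quantum ring becomes a product. Its factors come from the fixed components, and that of $F^j$ is a product of quantum rings of $Y_j$. The idempotent $\mathfrak e$ lies in exactly one factor.

Now $\phi([F^j])=\prod_{i\ne j}(x-i)$ does not vanish at $o_j$. On the other hand, by Lemma \ref{flagmaster}(3), the class $M^W[F^j]$ restricts to zero modulo $\mm$ on every other fixed component. By \eqref{loceq} and \eqref{ring}, $[F^j]$ is then zero modulo $\mm$ in their factors. Hence $\mathfrak e$ lies in one of the quantum rings of $Y_j$.

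If $Y_j$ is minimal, this ring is local. Indeed, at the origin all curves have $c_1\cdot d\le0$. Every non-scalar term of $\sigma^0$ has degree at least one, either by the condition on ages or by Proposition \ref{flag}(3). So the product does not lower degrees, and the classes of positive degree form a nilpotent ideal. The part of degree zero is spanned by $1$, because $Y_j$ is connected with trivial generic stabilizer. Thus $\mathfrak e$ is the unit of this factor.

By hypothesis some $Y_j$ is minimal. Let $\Pi=\sum_k\Pi_kz^k$ be the orthogonal projector onto the corresponding summand of Proposition \ref{flag}. It commutes with the quantum connection, and $\Pi_0=\mathfrak e\star$. The equation $\Pi^2=\Pi$ gives the diagonal blocks of $\Pi_k$ in terms of the earlier coefficients. Commutation with $z\partial_{\mathfrak e}+\mathfrak e\star$ gives the other blocks:
\[
[\Pi_0,\Pi_k]=-\partial_{\mathfrak e}\Pi_{k-1}.
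\]
So $\Pi$ is defined over $\kk(\Sigma)[[Q,\theta]]$. By Remark \ref{split}, its image splits off from $\Omega^W_\theta$ over this ring. Choose a basis as in that remark, and let $\Xi$ be the resulting CohFT.

Now let $j\in J$ be arbitrary, and expand at $o_j$. Let $\Pi'$ be the projector onto the summand $(\Omega^{Y_j}_{\sigma_j})^{e_j}$ whose ring contains $\mathfrak e$. The operator $(1-\Pi')\Pi$ commutes with the connection, so its lowest coefficient in $z$ commutes with $\mathfrak e\star$. That coefficient is fixed by $\mathfrak e\star$ on the right and killed by it on the left, so it is zero. Hence the image of $\Pi$ lies in that of $\Pi'$. Both split off, which gives \eqref{summand}. If $Y_j$ is minimal then $\Pi=\Pi'$, so $\Xi'_j=0$. The map $\theta\mapsto\sigma_j$ is a submersion by \eqref{ring}.

It remains to replace $\kk$ by $\C$. Absorb the scalar and divisor parts of $\sigma_j$ modulo $\mm$. By Proposition \ref{flag}(2) and Remark \ref{finite}, each coefficient of \eqref{summand} is then a finite identity. The constants that occur generate a countable subfield of $\kk$, which embeds in $\C$. The curve $\Sigma$ and the Gromov-Witten classes are defined over $\Q$, so the embedding does not change them. This completes the proof of Theorem \ref{general}. \qed

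\end{document}
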